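\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}
\newcommand{\LN}{\mathcal L_N}\newcommand{\M}{\mathcal M}\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}

\title{Nonlinear diffusion in disordered quantum spin systems with noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider interacting quantum spins on a $d$-dimensional lattice that evolve under a particle-conserving Hamiltonian of finite range and are subject to white noise. The coefficients form a stationary and ergodic random field. Under an algebraic non-degeneracy condition we prove that the diffusively rescaled particle density converges to the solution of a nonlinear diffusion equation. The initial states are only required to have a macroscopic density profile. The condition holds for the XXZ model with dephasing of any positive strength, with or without disorder. In one dimension the noise may even be confined to an arbitrarily small fraction of the sites. The diffusion matrix is uniformly elliptic and is defined by a cell problem on a noncommutative probability space. We also prove that it is the limit of a periodic representative volume element (RVE) approximation, which takes the form of a finite-volume Green--Kubo formula.
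\end{abstract}

\tableofcontents

\section{Introduction}
Conserved quantities in generic quantum lattice systems at high temperature are expected to spread diffusively. To derive this from the microscopic dynamics is a basic problem of statistical mechanics, see the review \cite{Ber21}. Systems with noise are a natural place to start. Noise is present in experiments, and it is believed to remove the two best-known obstructions to diffusion, integrability and localization.

In this paper we consider spins $\frac12$, viewed as hard-core particles, whose density matrix obeys a Lindblad equation
\begin{equation}\label{eq:intro}
\dot\rho=-\ii\sum_x[h_x,\rho]-\frac12\sum_x[b_x,[b_x,\rho]].
\end{equation}
The operators $h_x$ and $b_x$ are self-adjoint, act near the site $x\in\Z^d$, conserve the particle number, and may be random. The standard example is the XXZ model in a random field with dephasing noise $b_x=\sqrt\gamma\,n_x$, where $n_x$ is the occupation number.

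For a single particle, noise-induced diffusion is a theorem. It was proved for Markovian noise by Kang and Schenker \cite{KS09}, and in the presence of disorder by Schenker \cite{Sch15} and by Fr\"ohlich and Schenker \cite{FS16}. The non-interacting XX chain with dephasing can be solved exactly, because the equations for its correlation functions close \cite{Zni10a,MEP16}. Interactions destroy this structure. For interacting chains, diffusion has been observed numerically, both without disorder \cite{Zni10b} and with disorder \cite{Zni17}. Effective dynamics have been derived in the limit of strong noise \cite{BBJ17}, and Han and Hartnoll \cite{HH18} bound the diffusivity from above, assuming that transport is diffusive. On the Euler scale, Nachtergaele and Yau \cite{NY03} derive hydrodynamic equations for fermions without noise, conditional on ergodicity and cutoff assumptions. To our knowledge, the derivation of a diffusion equation for the interacting XXZ model at fixed dephasing strength has remained open, even for the chain without disorder.

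Our main result, Theorem~\ref{T:hom}, solves this problem in every dimension. We show that the diffusively rescaled density converges to the solution of
\begin{equation}\label{eq:pde}
\partial_tu=\nabla\cdot\big(D(u)\nabla u\big),
\end{equation}
and that the microscopic current obeys Fick's law. The result holds for almost every realization of a bounded, stationary and ergodic disorder. We need no smallness of the interaction, and the noise can be arbitrarily weak. By Theorem~\ref{T:cell} the matrix $D$ is deterministic, bounded and uniformly positive. Hence neither ballistic transport nor localization survives on the macroscopic scale. In Theorem~\ref{T:RVE} we prove that $D$ is the limit of the Green--Kubo matrices of finite periodic samples.

The proof transfers an idea of Haberland, Jaap, Neukamm, Sander and Varga \cite{Hab22}, who prove convergence of periodic RVEs for elastoplastic spring networks by means of the stochastic unfolding of \cite{NV18}. They recenter a periodic sample at each of its sites, pass to a weak limit that solves an auxiliary problem on the probability space, and identify the limit by uniqueness. We recenter the environment and the quantum state together. The probability space is then replaced by an algebra of random local observables with a trace, and gradients are replaced by commutators.

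In the language of classical particle systems, \eqref{eq:intro} is a non-gradient model. The method of Varadhan \cite{Var93} and Quastel \cite{Qua92} for such models has been extended to disordered lattice gases \cite{FM03} and to oscillator chains with elliptic noise \cite{OS13}; see \cite{GMN24} for an approach through quantitative homogenization. The method asks for a spectral gap and a sector condition relative to the noise, cf.~\cite{Oll19}. Both fail for dephasing, which does not move any particle. We replace them by a commutator argument in the spirit of Villani's hypocoercivity \cite{Vil09}, applied to the Wigner--Yanase skew information (Lemma~\ref{L:apriori}). From the classical theory we borrow the idea of the two-block estimate \cite{GPV88} and Varadhan's characterization of closed forms. Lemma~\ref{L:pot} is a noncommutative and random version of the latter. Its proof uses an expansion by degree, an idea familiar from exclusion processes \cite{Qua92,EMY94}.

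Our results are qualitative. They give no rate of convergence, and the constants are not uniform as the noise is removed.

\section{Lindblad model for random spin systems}\label{S:model}
We first introduce observables that depend on a random environment, and then the dynamics.

\subsection{Observables and environments}
For a finite set $\Lambda\subset\Z^d$ consider $(\mathbb C^2)^{\otimes\Lambda}$ with the basis $|\eta\rangle$, $\eta\in\{0,1\}^\Lambda$. Let $\sigma_x^\pm$ be the raising and lowering operators, $n_x:=\sigma_x^+\sigma_x^-$ and $Z_x:=1-2n_x$. An operator is \emph{neutral} if it commutes with $\sum_xn_x$. We write $\mathfrak N_\Lambda$ for the algebra of neutral operators on $\Lambda$, and $\|\cdot\|_\infty$ for the operator norm. Let $W^i$ be the unitary that swaps the sites $0$ and $e_i$, and set
\[
\mathsf G:=\{Z_0,W^1,\dots,W^d\}.
\]
If $\Lambda$ is a box, the translates of these operators with support in $\Lambda$ generate a finite group $\mathsf U_\Lambda$, whose linear span is $\mathfrak N_\Lambda$.

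For $r\in[0,1]$ let $\nu_r$ be the diagonal product state with $\nu_r(n_x)=r$, and let $\chi(r):=r(1-r)$. The density matrix of $\nu_r$ is a function of the particle number. Therefore $\nu_r(fg)=\nu_r(gf)$ for neutral $f,g$.

On the environment we assume:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} (Stationarity and ergodicity) $\Omega$ is a compact metric space with an action $\{\tau_z\}_{z\in\Z^d}$ by homeomorphisms and an invariant, ergodic Borel probability measure with expectation $\E$.
\item\label{S2} (Periodic samples) We are given $\omega_N\in\Omega$ with $\tau_{Nz}\omega_N=\omega_N$ for all $z$, such that for all $\varphi\in C(\T^d)$ and $F\in C(\Omega)$,
\[
N^{-d}\sum_{x\in\T_N}\varphi(x/N)F(\tau_x\omega_N)\to\E[F]\int_{\T^d}\varphi\,dx.
\]
Here $\T_N:=\Z^d/N\Z^d$ and $\T^d:=\R^d/\Z^d$.
\end{enumerate}

\begin{example}[Periodization]\label{E:per}
Let $\Omega=K^{\Z^d}$ with a compact set $K$ of parameters and any stationary, ergodic law. Let $\omega_N$ be the periodic extension of the restriction of $\omega$ to $[0,N)^d$. By the ergodic theorem, \ref{S2} holds for almost every $\omega$.
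\end{example}

Let $\C:=\bigcup_\Lambda C(\Omega;\mathfrak N_\Lambda)$ be the algebra of random local observables. For $f\in\C$ we define $(S_zf)(\omega)$ as the translate by $z$ of the operator $f(\tau_z\omega)$. For $x\in\T_N$ we set
\[
f_x:=(S_xf)(\omega_N),
\]
which for large $N$ is an operator on $(\mathbb C^2)^{\otimes\T_N}$. Throughout, $N$ is large compared with the supports of the finitely many elements of $\C$ under consideration.

\subsection{The dynamics}
The model is specified by a local Hamiltonian $h$ and a finite set $\mathsf B$ of noise operators. We write $Af:=\sum_z\ii[S_zh,f]$ and assume:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $h$ and all $b\in\mathsf B$ are self-adjoint elements of $C(\Omega;\mathfrak N_\Lambda)$ for some box $\Lambda$, which is fixed from now on.
\item\label{A2} The algebra $\mathcal G$ generated by $C(\Omega)$ and $\{A^kS_zb:\ k\ge0,\ z\in\Z^d,\ b\in\mathsf B\}$ contains $\mathsf G$.
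\end{enumerate}
Assumption \ref{A2} is a bracket condition of H\"ormander type. Note that $\mathcal G$ is invariant under $A$ and $S_z$. On $\C$ we define
\[
L_0f:=\ii[h,f]-\frac12\sum_{b\in\mathsf B}[b,[b,f]],\qquad Lf:=\sum_zS_zL_0S_{-z}f .
\]
On the torus, $L_x$ is defined like $L_0$ with $h_x,b_x$ in place of $h,b$, and $\LN:=\sum_{x\in\T_N}L_x$. Thus $\LN f_x=(Lf)_x$. A star on any of these maps means that $h$ is replaced by $-h$. On neutral operators this gives the adjoint with respect to both $\Tr$ and $\nu_r$. The diffusively rescaled evolution of a density matrix is
\[
\rho^N_t:=\exp(tN^2\LN^*)\rho_0^N .
\]
The \emph{current} in direction $a\in\R^d$ is $j^a:=L_0\sum_{z\in\Lambda}(a\cdot z)n_z\in\C$.

\begin{example}[XXZ model with dephasing]\label{E:XXZ}
Let $\mathsf B=\{\sqrt\gamma\,n_0\}$ and
\[
h=\sum_{i=1}^d\big(t_i\sigma_0^+\sigma_{e_i}^-+\bar t_i\sigma_0^-\sigma_{e_i}^++g_in_0n_{e_i}\big)+vn_0,
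\]
where $t_i\in\mathbb C\setminus\{0\}$, $g_i,v\in\R$ and $\gamma>0$ are continuous functions of $\omega$. Then $\mathcal G$ contains all $n_z$, hence all projections $|\eta\rangle\langle\eta|$ on a large box. If $\eta\ne\eta'$ are exchanged by $W^i$, then $\langle\eta'|An_0|\eta\rangle$ has modulus $|t_i|$. Therefore $|\eta'\rangle\langle\eta|\in\mathcal G$, and \ref{A2} follows. The same argument applies to every Hamiltonian of finite range whose matrix elements for nearest-neighbor jumps never vanish.
\end{example}

\begin{example}[Dilute noise]\label{E:dilute}
Combine Examples~\ref{E:per} and \ref{E:XXZ} for $d=1$, but let $\gamma$ take the values $0$ and $\gamma_0>0$. Fix any $R\ge2$ and suppose that almost surely every interval of $R$ sites contains two adjacent noisy sites. We restrict $\Omega$ to the environments with this property for intervals of $2R$ sites. They include the periodizations.

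Then \ref{A2} holds, by a propagation argument of the kind used in \cite{Bur09}. Let $F$ be the indicator of a closed and open subset of $\Omega$ with $Fn_{x-1},Fn_x\in\mathcal G$. The operator
\[
c:=n_{x-1}(An_x)n_{x-1}+(1-n_{x-1})(An_x)(1-n_{x-1})
\]
satisfies $Fc\in\mathcal G$ and $c^2=\frac12|S_xt_1|^2(1-Z_xZ_{x+1})$. Hence $Fn_{x+1}\in\mathcal G$. We partition $\Omega$ according to the nearest noisy pair to the left of the origin and iterate. This gives $n_0\in\mathcal G$, and we conclude as in Example~\ref{E:XXZ}.
\end{example}

\section{The homogenized equation}
We assume \ref{S1}, \ref{S2}, \ref{A1} and \ref{A2} for the rest of the paper.

\subsection{Definition of the diffusion matrix}
For $f\in\C$ set $\langle f\rangle_r:=\E[\nu_r(f)]$ and $\|f\|_r^2:=\langle f^*f\rangle_r$. Let $\mathcal H_r$ be the associated Hilbert space. Let $\C_0$ be the linear span of the commutators $[P,g]$ with $P,g\in\C$. It contains $Lf$ for all $f\in\C$. It also contains
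\begin{equation}\label{eq:C0}
n_{e_i}-n_0=[W^i,(n_0-r)W^i]\qquad\text{and}\qquad j^a=L_0\sum_{z\in\Lambda}(a\cdot z)(n_z-r).
\end{equation}
Elements of $\C_0$ have mean zero in every state $\nu_r$. Along the evolution their expectations turn out to be of order $1/N$. The next definition describes the coefficient of $1/N$.

\begin{definition}[Response]
For a linear functional $\ell$ on $\C_0$, $r\in[0,1]$ and $P\in\C$ set
\[
\|\ell\|_P:=\sup\big\{|\ell([P,g])|:\ g\in\C,\ \|g\|_r\le1\big\},\qquad \|\ell\|^2:=\sum_{G\in\mathsf G}\|\ell\|_G^2 .
\]
We call $\ell$ a \emph{response at density $r$} if $\|\ell\|<\infty$ and $\ell\circ S_z=\ell$ for all $z$. Its \emph{slope} is the vector $(\ell(n_{e_i}-n_0))_{i=1}^d$. It is \emph{harmonic} if $\ell(Lf)=0$ for all $f\in\C$.
\end{definition}

\begin{theorem}[Cell problem]\label{T:cell}
For every $r\in(0,1)$ and $p\in\R^d$ there is exactly one harmonic response $\ell^p_r$ at density $r$ with slope $p$. The formula
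\[
a\cdot D(r)p:=-\ell_r^p(j^a)
\]
defines a continuous function $D:(0,1)\to\R^{d\times d}$. There is a constant $C$ such that $|D(r)|\le C$ and $p\cdot D(r)p\ge|p|^2/C$ for all $r$ and $p$.
\end{theorem}
The values of $D$ at the endpoints play no role, and we set $D(0)=D(1)=\operatorname{Id}$.

\subsection{Convergence of the spin system to the homogenized equation}
Let $\M:=\{u\in L^2(\T^d):0\le u\le1\}$, which is compact and metrizable in the weak topology. The empirical density $\pi_N$ is the function that equals $n_x$ on $(x+[0,1)^d)/N$. The $n_x$ commute, so in the state $\rho_t^N$ the empirical density has a law $\mu_t^N$ on $\M$. Weak solutions of \eqref{eq:pde} are defined in Appendix~\ref{A:pde}.

\begin{theorem}[Hydrodynamic limit]\label{T:hom}
Let $\rho_0^N$ be any density matrices with $\mu_0^N\to\delta_{u_0}$ weakly for some $u_0\in\M$. Then \eqref{eq:pde} has a unique weak solution $u$ with $u(0)=u_0$, and
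\[
\mu_t^N\to\delta_{u(t)}\qquad\text{for all }t\ge0.
\]
Moreover, local equilibrium and Fick's law hold: for all $\varphi\in C_c^\infty((0,\infty)\times\T^d)$, $f\in\C$ and $a\in\R^d$,
\begin{align*}
\int N^{-d}\sum_x\varphi(t,\tfrac xN)\Tr(\rho_t^Nf_x)\,dt&\to\iint\varphi\,\langle f\rangle_{u(t,x)}\,dx\,dt,\\
\int N^{-d}\sum_x\varphi(t,\tfrac xN)\,N\Tr(\rho_t^Nj^a_x)\,dt&\to-\iint\varphi\,a\cdot D(u)\nabla u\,dx\,dt.
\end{align*}
\end{theorem}

\begin{remark}[Individual noise trajectories]
The Lindblad evolution is the average of the unitary evolutions in which each $b_x$ is added to the Hamiltonian with an independent white noise coefficient. The probability that $\pi_N$ lies outside a neighborhood of $u(t)$ is linear in the state. By Markov's inequality it therefore tends to zero, in probability, along these unitary evolutions too.
\end{remark}

\section{Representative volume element approximation}\label{S:RVE}
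The cell problem involves infinitely many spins and the whole probability space. We approximate it by a finite-dimensional problem for the single sample $\omega_N$.

Let $\hat j^p:=L_0^*\sum_{z\in\Lambda}(p\cdot z)n_z$, $J^p:=\sum_xj_x^p$ and $\hat J^p:=\sum_x\hat j_x^p$. We define the periodic corrector and the corrected linear profile centered at $x$ by
\begin{equation}\label{eq:corr}
\phi^p:=\int_0^\infty e^{s\LN^*}\hat J^p\,ds,\qquad U^x:=\phi^p+\sum_{z\in\Z^d\cap(-N/2,N/2]^d}(p\cdot z)\,n_{x+z}.
\end{equation}
The integral converges by Lemma~\ref{L:erg} below. The RVE approximation $D_N$ of $D$ is given by
\begin{equation}\label{eq:DN}
a\cdot D_N(r)p:=-\frac1{\chi(r)N^d}\sum_{x\in\T_N}\nu_r(U^xj^a_x).
\end{equation}

\begin{remark}[Green--Kubo formula]
If the noise operators are diagonal, as in Examples~\ref{E:XXZ} and \ref{E:dilute}, then $\hat J^p=-J^p$ and the linear part of $U^x$ does not contribute. Hence
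\[
a\cdot D_N(r)p=\frac1{\chi(r)N^d}\int_0^\infty\nu_r\big(J^p\,e^{s\LN}J^a\big)\,ds .
\]
\end{remark}

\begin{theorem}[Convergence of the approximation]\label{T:RVE}
As $N\to\infty$, $D_N\to D$ locally uniformly in $(0,1)$.
\end{theorem}
All three theorems are proved in the next section.

\section{Proofs}\label{S:proofs}
\subsection{Preliminaries and auxiliary results}
Constants $C$ may depend on the model and on the observables and test functions at hand, but not on $N$ or $r$. Every $P\in\C$ is a polynomial in the $S_zG$, $G\in\mathsf G$, with coefficients in $C(\Omega)$. The identity
\begin{equation}\label{eq:leibniz}
[PQ,g]=[P,Qg]+[Q,gP]
\end{equation}
thus shows that $\C_0$ is spanned by the commutators $[S_zG,g]$. It also shows that every response satisfies
\begin{equation}\label{eq:ellbound}
\|\ell\|_P\le C_P\|\ell\|,\qquad|\ell(L_0g)|\le C\|\ell\|\,\|g\|_r .
\end{equation}
We write $H:=\sum_xh_x$.

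\subsubsection{A priori estimates}
\begin{lemma}[Corrector]\label{L:erg}
For large $N$ the integral in \eqref{eq:corr} converges, and $\sum_xL_x^*U^x=0$. For each $x$, the operator $\LN^*U^x$ is supported at distance at least $N/4$ from $x$.
\end{lemma}
\begin{proof}
For the Hilbert--Schmidt norm $\|\cdot\|_2$ we have $\re\Tr(O^*\LN^*O)=-\frac12\sum_{x,b}\|[b_x,O]\|_2^2$. Let $O$ be an eigenvector of $\LN^*$ whose eigenvalue has real part zero. Then $O$ commutes with all $b_x$, and $[H,O]$ is a multiple of $O$. So the commutant of $O$ is an algebra that contains all $b_x$ and is invariant under $[H,\cdot]$. By \ref{A2}, $O$ commutes with all $Z_x$ and all swaps, and is therefore a function of the particle number.

Such functions are annihilated by $\LN$. Their orthogonal complement is thus invariant under $\LN^*$, and the semigroup decays exponentially there. The complement contains $\hat J^p$, which is a sum of commutators of neutral operators. Hence $\phi^p$ exists and $\LN^*\phi^p=-\hat J^p$. Both remaining claims follow, because $L_y^*U^x=L_y^*\phi^p+\hat j_y^p$ unless $y$ is within a bounded distance of the boundary of $x+(-N/2,N/2]^d$.
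\end{proof}

We treat the following two situations together.
\begin{enumerate}[label=(\alph*)]
\item $U^x:=(\rho_t^N)^{1/2}$ for all $x$, with $\rho_0^N$ neutral, and $\langle O,O'\rangle:=\re\Tr(O^*O')$.
\item $U^x$ is given by \eqref{eq:corr}, and $\langle O,O'\rangle:=\re\nu_r(O^*O')$.
\end{enumerate}
Let $\|\cdot\|$ be the corresponding norm on neutral operators. For a neutral operator $O$ supported within a bounded distance of $x$ set $\partial O:=\ii[U^x,O]$. This does not change when $x$ is moved by a bounded amount, and $\partial$ obeys the Leibniz rule. For $P,Q\in\C$ define
\[
I(P,Q):=N^{-d}\sum_x\langle\partial P_x,\partial Q_x\rangle,\quad I(P):=I(P,P),\quad
\D:=\sum_{G\in\mathsf G}I(G),\quad\D_0:=\frac12\sum_{b\in\mathsf B}I(b).
\]
We have $I(S_zP)=I(P)$, $I(F)=0$ for $F\in C(\Omega)$, and
\begin{equation}\label{eq:Ileib}
I(PQ)\le C\big(I(P)+I(Q)\big),\qquad\text{hence}\qquad I(P)\le C_P\D .
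\end{equation}
The noise only dissipates $\D_0$. The next lemma upgrades this to a control of $\D$.

\begin{lemma}[Control of the full gradient]\label{L:apriori}
In situation (a) we have $\int_0^\infty N^2\D\,dt\le C$, uniformly in the initial state. In situation (b) we have $\D\le C\D_0$.
\end{lemma}
\begin{proof}
In (a) we may assume by approximation that $\rho_0^N$ is positive definite. The evolution preserves this property.

\emph{Step 1. A differential inequality.}
Fix a self-adjoint $P\in\C$ and a site $x$. Set $O:=P_x$, and in this step let $\partial=\ii[U^x,\cdot]$ act on all neutral operators. In (a) let $V:=\rho_t^N$ and $\mathcal I(V):=\|[V^{1/2},O]\|^2$. In (b) let $V:=U^x$ and $\mathcal I(V):=\|[V,O]\|^2$. In both cases $\mathcal I$ is smooth and convex. In (a) this is the convexity of the skew information on positive matrices \cite{WY63,Lie73}.

If $\delta=\ii[B,\cdot]$ with $B$ neutral and self-adjoint, then $\mathcal I(e^{-s\delta}V)=\|\partial e^{s\delta}O\|^2$. We differentiate at $s=0$, once for $B=H$ and twice for $B=b_y$. Since $\mathcal I''\ge0$, we get
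\[
\mathcal I'(V)\big[-\ii[H,V]\big]=2\langle\partial P_x,\partial(AP)_x\rangle,\qquad
\mathcal I'(V)\big[\tfrac12\delta^2V\big]\le\langle\partial O,\partial\delta^2O\rangle+\|\partial\delta O\|^2 .
\]
The last expression vanishes unless $|y-x|\le C$. By the identity $\partial\delta O'=\delta\partial O'+\ii[\partial b_y,O']$, it differs from
\[
\langle\partial O,\delta^2\partial O\rangle+\|\delta\partial O\|^2=0
\]
by at most $C\|\partial b_y\|(\|\partial O\|+\|\partial b_y\|)$. Summing over $y$ and $b$ and averaging over $x$ gives
\[
N^{-d}\sum_x\mathcal I'(V)[\LN^*V]\le2I(P,AP)+C_P(\D_0\D)^{1/2}.
\]
In (b) the left-hand side is zero, since $\LN^*U^x$ commutes with $P_x$ by Lemma~\ref{L:erg}. In (a) it equals $N^{-2}\frac d{dt}I(P)$, and $0\le I(P)\le C_P$.

In (a) let a bar denote $N^2\int_0^T\cdot\,dt$ and set $\kappa:=1$. In (b) let the bar have no effect and set $\kappa:=0$. In both cases we obtain, with $C_P$ independent of $T$,
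\begin{equation}\label{eq:hypo}
-\bar I(P,AP)\le C_P\big((\bar\D_0\bar\D)^{1/2}+\kappa\big).
\end{equation}

\emph{Step 2. Induction over commutators.}
Call $Q\in\C$ \emph{controlled} if for every $\theta>0$ there is $C_\theta$ such that $\bar I(Q)\le\theta\bar\D+C_\theta(\bar\D_0+\kappa)$ for large $N$. By \eqref{eq:Ileib} the controlled elements form a shift-invariant algebra, which contains $C(\Omega)$ and $\mathsf B$.

Let $Q$ be self-adjoint and controlled. For $\eps\in(0,1)$ and $P:=Q-\eps AQ$ we have
\[
-I(P,AP)=\eps I(AQ)-I(Q,AP)-\eps^2I(AQ,A^2Q).
\]
Thus \eqref{eq:Ileib} and \eqref{eq:hypo} imply
\[
\bar I(AQ)\le C_Q\,\eps\bar\D+C_{Q,\eps}\big((\bar I(Q)\bar\D)^{1/2}+(\bar\D_0\bar\D)^{1/2}+\kappa\big).
\]
We first choose $\eps$ small, then apply Young's inequality, and then use that $Q$ is controlled. This shows that $AQ$ is controlled. By induction all $A^kb$ are controlled, and by \ref{A2} so is every $G\in\mathsf G$. The choice $\theta=1/(2d+2)$ yields $\bar\D\le C(\bar\D_0+\kappa)$. This proves the claim in (b).

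\emph{Step 3. Entropy production.}
In (a) we compute in an eigenbasis of $\rho_t^N$, with eigenvalues $\lambda_k$:
\[
-\frac d{dt}\Tr(\rho_t^N\log\rho_t^N)=\frac{N^2}2\sum_{x,b}\sum_{k,l}|(b_x)_{kl}|^2(\lambda_k-\lambda_l)(\log\lambda_k-\log\lambda_l)\ge4N^{d+2}\D_0 .
\]
Here we used $(\lambda-\lambda')(\log\lambda-\log\lambda')\ge4(\sqrt\lambda-\sqrt{\lambda'})^2$. The entropy takes values in $[0,N^d\log2]$. Hence $\bar\D_0\le1$, and Step~2 completes the proof.
\end{proof}

\subsubsection{Responses with zero slope}
Fix $r\in(0,1)$. Each $f\in\C$ defines a response
\[
\ell_f(g):=\sum_z\langle(S_zf)g\rangle_r\quad(g\in\C_0),\qquad\text{with}\qquad\|\ell_f\|_P=\Big\|\sum_z[S_zf,P]\Big\|_r .
\]
Both sums are finite. These responses play the role of the potential fields of stochastic homogenization.

\begin{lemma}[Approximation by potentials]\label{L:pot}
If $\ell$ is a response with slope zero, then $\inf_{f\in\C}\|\ell-\ell_f\|=0$.
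\end{lemma}
\begin{proof}
\emph{Step 1. Decomposition by type.}
Set $\psi_x:=\chi(r)^{-1/2}(n_x-r)$. A \emph{word of type $(k,m)$} is a product, over distinct sites, of $k$ factors $\psi_x$, $m$ factors $\chi(r)^{-1/4}\sigma_x^+$ and $m$ factors $\chi(r)^{-1/4}\sigma_x^-$. The words are orthonormal for $\nu_r$, and $\mathcal H_r=\bigoplus_wL^2(\Omega)w$.

Let $\Pi$ be the orthogonal projection onto the words of one type. It preserves $\C$ and commutes with the shifts. It also commutes with $\nabla_Gg:=GgG-g$ whenever $G$ is a translate of an element of $\mathsf G$. Since $[G,g]=\nabla_G(gG)$, the space $\C_0$ is invariant under $\Pi$, and $\|\ell\|_G$ is the norm of the functional $\ell\circ\nabla_G$ on $\mathcal H_r$. Therefore each $\ell\circ\Pi$ is a response with slope zero, and the sum of these over all types converges to $\ell$ in norm.

We may thus assume $\ell=\ell\circ\Pi$ for a single type $(k,m)$. Constants may now depend on the type. For the type $(0,0)$ we have $\ell=0$. Below, $\sum'$ denotes a sum over representatives modulo translations.

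\emph{Step 2. The case $m\ge1$.}
If $w$ contains $\sigma_x^\pm$, then $\nabla_{Z_x}w=-2w$. Hence there are $c_w\in L^2(\Omega)$ with $\ell(Fw)=\E[c_wF]$ for all $F\in C(\Omega)$. Translating $w$ by $z$ turns $c_w$ into $c_w\circ\tau_z$. Choosing representatives that contain $\sigma_0^+$, we find $\sum'_w\E|c_w|^2\le\|\ell\|_{Z_0}^2$.

Conversely, for each $G$ at most $2(k+2m)$ translates of a word satisfy $\nabla_Gw\ne0$. So every response of this type obeys $\|\ell\|^2\le C\sum'_w\E|c_w|^2$. For a finite sum $f=\sum'_w\tilde c_ww^*$ with $\tilde c_w\in C(\Omega)$, the response $\ell_f$ has the coefficients $\tilde c_w$. Thus $\|\ell-\ell_f\|^2\le C\sum'_w\E|c_w-\tilde c_w|^2$, which can be made arbitrarily small.

\emph{Step 3. The case $m=0$: extension to a full lattice.}
The words are now $\psi_B=\prod_{x\in B}\psi_x$ with $|B|=k\ge1$. Call two such sets \emph{adjacent} if one arises from the other by moving a point to a vacant neighboring site. Any two sets are joined by a chain of adjacent sets. Hence there are $c(B',B)\in L^2(\Omega)$ with
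\[
\ell\big(F(\psi_{B'}-\psi_B)\big)=\E[c(B',B)F].
\]
They satisfy $c(B'',B)=c(B'',B')+c(B',B)$, $c(B'+z,B+z)=c(B',B)\circ\tau_z$, and
\begin{equation}\label{eq:normc}
\|\ell\|^2=\sideset{}{'}\sum_{(B',B)\text{ adjacent}}\E|c(B',B)|^2 .
\end{equation}

For $\mathbf x=(x_1,\dots,x_k)\in(\Z^d)^k$ define $\beta(\mathbf x):=\{y_1,\dots,y_k\}$ recursively: $y_l$ is the first of the points $x_l,x_l+e_1,x_l+2e_1,\dots$ that differs from $y_1,\dots,y_{l-1}$. Then $|y_l-x_l|<k$, and $y_l=x_l$ for all $l$ if the $x_l$ are distinct.

Let $\mathcal K$ be the Hilbert space of maps $v:(\Z^d)^k\to L^2(\Omega)$ with
\[
v(x_1+z,\dots,x_k+z)=v(\mathbf x)\circ\tau_z,\qquad\|v\|_{\mathcal K}^2:=\sideset{}{'}\sum_{\mathbf x}\E|v(\mathbf x)|^2<\infty .
\]
For each of the $dk$ coordinate vectors $\mathbf e$ set $v_{\mathbf e}(\mathbf x):=c(\beta(\mathbf x+\mathbf e),\beta(\mathbf x))$.

We claim that $v_{\mathbf e}\in\mathcal K$. Consider the union of the cubes of radius $k$ around the $x_l$. Each of its connected components has bounded size and contains the same positive number of points of $\beta(\mathbf x)$ and of $\beta(\mathbf x+\mathbf e)$. The two sets are therefore joined by a chain of bounded length, with all moves inside components. Every $x_l$ lies within a bounded distance of each set in this chain. So a given adjacent pair is used by only boundedly many $\mathbf x$, and the claim follows from \eqref{eq:normc}.

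\emph{Step 4. The case $m=0$: approximation.}
The shifts $v\mapsto v(\cdot+\mathbf e)$ are commuting unitaries on $\mathcal K$. Set $d_{\mathbf e}v:=v(\cdot+\mathbf e)-v$ and $\Delta:=\sum_{\mathbf e}d_{\mathbf e}^*d_{\mathbf e}$. The additivity of $c$ gives $d_{\mathbf e}v_{\mathbf e'}=d_{\mathbf e'}v_{\mathbf e}$. Hence, for $\lambda>0$,
\[
d_{\mathbf e}\Big((\lambda+\Delta)^{-1}\sum_{\mathbf e'}d_{\mathbf e'}^*v_{\mathbf e'}\Big)=(\lambda+\Delta)^{-1}\Delta v_{\mathbf e}.
\]
As $\lambda\to0$ the right-hand side tends to $v_{\mathbf e}$ minus its projection onto $\ker\Delta$. Elements of $\ker\Delta$ do not depend on $\mathbf x$. For $k\ge2$ they vanish, since there are infinitely many translation classes. For $k=1$ they are constants by ergodicity, and the projection vanishes because $\ell$ has slope zero.

Thus there is $g\in\mathcal K$ with $\sum_{\mathbf e}\|v_{\mathbf e}-d_{\mathbf e}g\|_{\mathcal K}^2$ arbitrarily small. By density we may take $g$ continuous in $\omega$ and supported on finitely many translation classes. Let $\tilde c(B)$ be the mean of $g(\mathbf x)$ over the $k!$ enumerations $\mathbf x$ of $B$, and let $f:=\sum'_B\tilde c(B)\psi_B$. The response $\ell_f$ has the coefficients $\tilde c(B')-\tilde c(B)$. The enumerations of two adjacent sets can be paired so that they differ by some $\pm\mathbf e$. Jensen's inequality and \eqref{eq:normc} now give $\|\ell-\ell_f\|^2\le C\sum_{\mathbf e}\|v_{\mathbf e}-d_{\mathbf e}g\|_{\mathcal K}^2$.
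\end{proof}

\begin{lemma}[Uniqueness]\label{L:unique}
A harmonic response with slope zero vanishes.
\end{lemma}
\begin{proof}
For $f\in\C$ let $\Gamma$ be the finite sum of those $S_zf$ whose support meets $\Lambda$. The average $\bar\Gamma$ of $V\Gamma V^*$ over $V\in\mathsf U_\Lambda$ commutes with $\mathfrak N_\Lambda$, so $L_0\bar\Gamma=0$. Moreover,
\[
\|\Gamma-\bar\Gamma\|_r\le\max_{V\in\mathsf U_\Lambda}\|[\Gamma,V]\|_r\le C\|\ell_f\|.
\]
For any response $\ell'$, shift invariance and \eqref{eq:ellbound} therefore give
\begin{equation}\label{eq:sector}
|\ell'(Lf)|=|\ell'(L_0(\Gamma-\bar\Gamma))|\le C\|\ell'\|\,\|\ell_f\| .
\end{equation}
We also have $\|\ell_{f^*}\|=\|\ell_f\|$ and
\[
-\re\ell_f(Lf^*)=-\re\langle\Gamma\,L_0\Gamma^*\rangle_r=\frac12\sum_b\|[b,\Gamma]\|_r^2=\frac12\sum_b\|\ell_f\|_b^2 .
\]
Now let $\ell$ be harmonic with slope zero. Then
\[
\frac12\sum_b\|\ell_f\|_b^2=\re(\ell-\ell_f)(Lf^*)\le C\|\ell-\ell_f\|\,\|\ell_f\|.
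\]
By Lemma~\ref{L:pot} we may let $\ell_f\to\ell$, and we find $\|\ell\|_b=0$ for all $b\in\mathsf B$. Consequently $\ell(Af)=\ell(Lf)=0$ for all $f\in\C$.

By \eqref{eq:leibniz} the set $\{P:\|\ell\|_P=0\}$ is an algebra. It contains $C(\Omega)$ and all $S_zb$. It is invariant under $A$, because $[AP,g]=A[P,g]-[P,Ag]$. By \ref{A2} it contains $\mathsf G$, so $\ell=0$.
\end{proof}

\subsection{Proof of Theorems~\ref{T:cell} and \ref{T:RVE}}
We work in situation (b). Recentering the corrected profile at every site gives the functional
\[
\ell_N(f):=N^{-d}\sum_x\nu_r(U^xf_x),\qquad f\in\C_0 .
\]

\emph{Step 1. Properties of $\ell_N$.}
Since $\nu_r(U^x\,\ii[P_x,g_x])=\nu_r((\partial P_x)g_x)$, the functional $\ell_N$ is shift invariant and
\begin{equation}\label{eq:ellN}
|\ell_N([P,g])|^2\le I(P)\,N^{-d}\sum_x\nu_r(g_x^*g_x).
\end{equation}
The operator $\LN^*U^x$ has mean zero, and by Lemma~\ref{L:erg} its support is disjoint from that of $f_x$. As $\nu_r$ is a product state, $\ell_N(Lf)=0$ for each $f\in\C$ and large $N$. Finally, $\ell_N(n_{e_i}-n_0)=\chi(r)p_i$, because the contribution of $\phi^p$ telescopes.

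\emph{Step 2. Bounds.}
By Lemma~\ref{L:erg} we have $\sum_x\nu_r(U^xL_x\phi^p)=0$. Since $L_xU^x=j_x^p+L_x\phi^p$, this yields the energy identity
\[
\D_0=-N^{-d}\sum_x\nu_r(U^xL_xU^x)=-\ell_N(j^p)=\chi(r)\,p\cdot D_N(r)p .
\]
From \eqref{eq:C0} and \eqref{eq:ellN} we get $\chi(r)|p|^2\le\D$ and $|\ell_N(j^a)|\le C|a|(\chi(r)\D)^{1/2}$. With Lemma~\ref{L:apriori} it follows that
\[
\chi(r)|p|^2\le\D\le C\D_0\le C|p|(\chi(r)\D)^{1/2}.
\]
Hence $\D\le C\chi(r)|p|^2$, $|D_N(r)|\le C$ and $p\cdot D_N(r)p\ge|p|^2/C$.

\emph{Step 3. Conclusion.}
Let $r_N\to r\in(0,1)$ and define $\ell_N$ with the density $r_N$. By \eqref{eq:ellN}, Step~2 and \ref{S2},
\[
\limsup_{N\to\infty}|\ell_N([P,g])|\le C_P|p|\,\|g\|_r .
\]
Since $\mathcal H_r$ is separable, every subsequence has a further subsequence along which $\ell_N$ converges pointwise on $\C_0$. By Step~1 the limit is a harmonic response at density $r$ with slope $\chi(r)p$. This proves existence in Theorem~\ref{T:cell}. Lemma~\ref{L:unique} gives uniqueness, and with it linearity in $p$ and convergence of the whole sequence. Evaluating at $j^a$, we obtain $D_N(r_N)\to D(r)$. As the sequence $r_N\to r$ was arbitrary, $D$ is continuous and the convergence is locally uniform. The matrices $D_N$ are real, and their bounds pass to the limit.\qed

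\subsection{Proof of Theorem~\ref{T:hom}}
We expand the recentered state to first order in $1/N$. Step~2 identifies the leading term as a local equilibrium. Steps~3 and 4 show that the next term solves the cell problem.

Fix $T>0$. Averaging $\rho_0^N$ over conjugations with $\exp(\ii\theta\sum_xn_x)$ changes none of the quantities in the theorem. We may thus assume that we are in situation (a). We drop the index $N$ from $\rho_t^N$. Writing $[\rho,P]=\rho^{1/2}[\rho^{1/2},P]+[\rho^{1/2},P]\rho^{1/2}$, we see that all operators $P,O$ satisfy
\begin{equation}\label{eq:CS}
|\Tr(\rho_t[P,O])|\le\|[\rho_t^{1/2},P]\|_2\big(\Tr(\rho_tO^*O)^{1/2}+\Tr(\rho_tOO^*)^{1/2}\big).
\end{equation}
In particular, for any family of operators $(O^y)$,
\begin{equation}\label{eq:Ly}
\sum_{y\in\T_N}|\Tr(\rho_tL_yO^y)|\le CN^d\D^{1/2}\max_y\|O^y\|_\infty .
\end{equation}

\emph{Step 1. Compactness.}
By a \emph{polynomial} on $\M$ we mean a polynomial $\Psi$ in finitely many Fourier coefficients. Let $\Psi_N$ be the diagonal operator $\Psi(\pi_N)$, and let $\Psi_N^y$ be its average over the permutations of the sites in $y+\Lambda$. Then $\Psi_N^y$ commutes with $\mathfrak N_{y+\Lambda}$. These permutations move a mass of order $N^{-d}$ over a distance of order $N^{-1}$. The same holds for any other fixed box, and so
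\begin{equation}\label{eq:comm}
\|\Psi_N-\Psi_N^y\|_\infty\le CN^{-d-1},\qquad\|[P_y,\Psi_N]\|_\infty\le C_PN^{-d-1}\quad(P\in\C).
\end{equation}
By \eqref{eq:Ly} with $O^y=\Psi_N-\Psi_N^y$ we get $|\frac d{dt}\int\Psi\,d\mu_t^N|\le CN\D^{1/2}$. This is bounded in $L^2(0,T)$ by Lemma~\ref{L:apriori}. Polynomials are dense in $C(\M)$. By the Arzel\`a--Ascoli theorem there is a subsequence along which $\mu_t^N\to\mu_t$ for all $t\in[0,T]$. The curve $\mu_t$ is weakly continuous and $\mu_0=\delta_{u_0}$.

We write $\zeta=(t,x,u)$ and $dm:=dx\,\mu_t(du)\,dt$. We fix a Borel version of $(x,u)\mapsto u(x)$, for instance the upper limit of averages over small cubes.

\emph{Step 2. Local equilibrium.}
Let $\mathcal F$ be the span of the functions $\Phi(\zeta)=\varphi(t,x)\Psi(u)$, with $\varphi\in C_c^\infty((0,T)\times\T^d)$ and $\Psi$ a polynomial. On the algebraic tensor product $\mathcal F\otimes\C$ we define the unfolded state by
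\[
E_N(\Phi f):=\int_0^TN^{-d}\sum_x\varphi(t,\tfrac xN)\Tr(\rho_t\Psi_Nf_x)\,dt .
\]
We claim that
\begin{equation}\label{eq:loceq}
E_N(\Phi f)\to\int\Phi(\zeta)\langle f\rangle_{u(x)}\,dm .
\end{equation}
If $f\in\C_0$, the right-hand side is zero, and the left-hand side is $O(1/N)$ by \eqref{eq:CS}, \eqref{eq:comm} and Lemma~\ref{L:apriori}. Every off-diagonal matrix unit is a commutator with some $n_z$. It thus remains to consider $f=F\,n_B$ with $F\in C(\Omega)$, $n_B:=\prod_{z\in B}n_z$ and $|B|=k$.

Let $\eps>0$ be small and let $B'\subset[-\eps N,\eps N]^d$ have $k$ elements. There is a permutation operator $V$ with $Vn_BV^*=n_{B'}$ that moves at most $2k$ sites and is a product of at most $C\eps N$ nearest-neighbor swaps. By the Leibniz rule, its translates satisfy
\[
N^{-d}\sum_x\|[\rho_t^{1/2},V_x]\|_2\le C\eps N\D^{1/2}.
\]
Conjugation by $V_x$ changes $\Psi_N$ by $O(N^{-d})$. We apply \eqref{eq:CS} to $V_xOV_x^*-O=[V_x,OV_x^*]$ and use Lemma~\ref{L:apriori}. It follows that replacing $B$ by $B'$ changes $E_N(\Phi f)$ by at most $C\eps+o(1)$, uniformly in $B'$.

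Let $u^\eps(x)$ denote the mean of $u$ over $x+[-\eps,\eps]^d$. Averaging over $B'$ turns $n_{x+B'}$ into $\pi_N^\eps(x/N)^k+o(1)$. The functions $x\mapsto\Phi(t,x,u)u^\eps(x)^k$ are bounded and equicontinuous, so \ref{S2} applies to them uniformly in $(t,u)$. They also depend continuously on $u\in\M$. The averaged expression therefore converges to $\E[F]\int\Phi\,u^\eps(x)^k\,dm$. Letting $\eps\to0$ proves \eqref{eq:loceq}.

\emph{Step 3. The first-order term.}
Let $P\in\C$ and $g\in\mathcal F\otimes\C$. By \eqref{eq:comm}, moving a factor $\Psi_N$ past a local observable costs $O(N^{-d-1})$. Hence \eqref{eq:CS}, Lemma~\ref{L:apriori} and \eqref{eq:loceq}, applied to $g^*g$ and $gg^*$, give
\[
\limsup_{N\to\infty}|NE_N([P,g])|\le C_P\Big(\int\|g(\zeta)\|_{u(x)}^2\,dm\Big)^{1/2}.
\]
The right-hand side contains the norm of the separable Hilbert space $\int^\oplus\mathcal H_{u(x)}\,dm$. We pass to a further subsequence and apply the Riesz representation theorem. For each translate $G$ of an element of $\mathsf G$ we obtain a square integrable field $\xi_G(\zeta)\in\mathcal H_{u(x)}^*$ such that
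\[
NE_N([G,g])\to\int\xi_G(\zeta)\big(g(\zeta)\big)\,dm\qquad\text{for all }g\in\mathcal F\otimes\C.
\]
For a finite sum $f=\sum_G[G,g_G]\in\C_0$ we set $\ell_\zeta(f):=\sum_G\xi_G(\zeta)(g_G)$.

This is well defined for $m$-a.e.\ $\zeta$. Indeed, if $f=0$, then the last sum vanishes almost everywhere, because $\mathcal F$ is dense in $L^2(m)$. The null set can be chosen independently of the $g_G$, since $\xi_G(\zeta)$ is continuous and the spaces $C(\Omega;\mathfrak N_{\Lambda'})$ are separable. The same remark applies to the identities in Step~4. We have shown that $\int\|\ell_\zeta\|^2\,dm<\infty$, with the norm taken at density $u(x)$, and that
\begin{equation}\label{eq:first}
NE_N(\Phi f)\to\int\Phi(\zeta)\,\ell_\zeta(f)\,dm\qquad\text{for all }\Phi\in\mathcal F,\ f\in\C_0 .
\end{equation}

\emph{Step 4. Identification of the first-order term.}
For $f\in\C$, summation by parts and \eqref{eq:loceq} give
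\[
NE_N\big(\Phi(S_zf-f)\big)\to-\int(z\cdot\nabla_x\Phi)\langle f\rangle_{u(x)}\,dm .
\]
For $f\in\C_0$ the limit is zero, so $\ell_\zeta$ is shift invariant. Next take $f=n_0$ and $z=e_i$. We find that $u\in H^1(\T^d)$ for $\mu_t(du)\,dt$-a.e.\ $(t,u)$, and that $\ell_\zeta$ has slope $\nabla u(x)$. In particular,
\begin{equation}\label{eq:H1}
\int|\nabla u(x)|^2\,dm<\infty .
\end{equation}

To see that $\ell_\zeta$ is harmonic, let $f\in\C$. If $y+\Lambda$ meets the support of $f_x$, then $L_y(\Psi_Nf_x)=\Psi_NL_yf_x+O(N^{-d-1})$ by \eqref{eq:comm}. For all other $y$ we have $L_yf_x=0$ and $L_y(\Psi_Nf_x)=L_y((\Psi_N-\Psi_N^y)f_x)$. Thus \eqref{eq:Ly} yields
\[
\Big|N^{-2}\frac d{dt}\Tr(\rho_t\Psi_Nf_x)-\Tr\big(\rho_t\Psi_N(Lf)_x\big)\Big|\le CN^{-d-1}+CN^{-1}\D^{1/2}.
\]
We multiply by $N\varphi(t,x/N)$, average over $x$ and integrate by parts in time. By Lemma~\ref{L:apriori} we obtain $NE_N(\Phi Lf)=O(1/N)$. Hence $\ell_\zeta(Lf)=0$.

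So for $m$-a.e.\ $\zeta$, the functional $\ell_\zeta$ is a harmonic response at density $u(x)$ with slope $\nabla u(x)$. If $0<u(x)<1$, Theorem~\ref{T:cell} gives
\begin{equation}\label{eq:fick}
\ell_\zeta(j^a)=-a\cdot D(u(x))\nabla u(x).
\end{equation}
If $u(x)\in\{0,1\}$, then $\|n_z-u(x)\|_{u(x)}=0$. In that case both sides of \eqref{eq:fick} vanish by \eqref{eq:C0} and \eqref{eq:ellbound}.

\emph{Step 5. Conclusion.}
Let $\Psi$ be a polynomial and $\Psi'(x,u)$ its functional derivative. Let $\bar n_y$ be the mean of the occupation numbers in $y+\Lambda$. Taylor's formula gives, in operator norm,
\[
\Psi_N-\Psi_N^y=N^{-d-1}\nabla_x\Psi'(\tfrac yN,\pi_N)\cdot\sum_{z\in\Lambda}z\,(n_{y+z}-\bar n_y)+O(N^{-d-2}).
\]
We apply $N^2L_y$ and sum over $y$. By \eqref{eq:Ly} the remainder contributes at most $C\D^{1/2}$ to the expectation. By \eqref{eq:comm}, pulling $\nabla_x\Psi'$ out of $L_y$ costs $O(N^{-d})$ in total. For $\varphi\in C_c^\infty(0,T)$ we thus have
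\[
-\int_0^T\varphi'(t)\int\Psi\,d\mu_t^N\,dt=\sum_{i=1}^dNE_N\big(\varphi\,\partial_{x_i}\Psi'\,j^{e_i}\big)+o(1).
\]
Set $\mathbb D(r):=\int_0^rD$. By \eqref{eq:first}, \eqref{eq:fick} and the chain rule,
\[
\frac d{dt}\int\Psi\,d\mu_t=\int\!\!\int_{\T^d}\mathbb D(u(x)):\nabla_x^2\Psi'(x,u)\,dx\,\mu_t(du)
\]
in the sense of distributions. By approximation this extends to smooth functions of finitely many Fourier coefficients.

We identify $\M$ with a compact subset of $\R^{\mathbb N}$ through the coefficients in the real trigonometric basis $(\varphi_k)$. The last identity is then the continuity equation for the vector field $c_k(u):=\int\mathbb D(u):\nabla^2\varphi_k\,dx$, extended by zero. Each $c_k$ is bounded. It is Borel, as the pointwise limit of the continuous functions $u\mapsto c_k(u^\eps)$. By Theorem~\ref{T:super}, the $\mu_t$ are the time marginals of a probability measure on distributional solutions of $\partial_tu=\sum_{i,l}\partial_i\partial_l\mathbb D_{il}(u)$ with $u(0)=u_0$.

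By \eqref{eq:H1}, almost all of these curves are weak solutions of \eqref{eq:pde}. In particular a weak solution $u$ exists, and by Lemma~\ref{L:pde} it is unique. Hence $\mu_t=\delta_{u(t)}$. The two remaining claims are \eqref{eq:loceq} and \eqref{eq:first} with $\Psi=1$, combined with \eqref{eq:fick}. None of these limits depends on the subsequence, so the whole sequence converges.\qed

\appendix
\section{Weak solutions of the homogenized equation}\label{A:pde}
A \emph{weak solution} of \eqref{eq:pde} on $[0,T]$ is a continuous curve $u:[0,T]\to\M$ with $\nabla u\in L^2((0,T)\times\T^d)$ that solves the equation in the sense of distributions. Then $\partial_tu\in L^2(0,T;H^{-1})$, and so $u\in C([0,T];L^2)$. The following uniqueness argument is adapted from Chen and Perthame \cite{CP03}.

\begin{lemma}\label{L:pde}
Two weak solutions $u,v$ with $u(0)=v(0)$ coincide.
\end{lemma}
\begin{proof}
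Since $\nabla\cdot(D(u)\nabla u)=\sum_{i,l}\partial_i\partial_l\mathbb D_{il}(u)$, we may replace $D$ by its symmetric part. Set $\Sigma:=D^{1/2}$ and $M(r,s):=D(r)+D(s)-2\Sigma(r)\Sigma(s)$. Let $\eta(r):=(r^2+\eps^2)^{1/2}$, and let $\varphi=\varphi(x-y)\ge0$ be smooth. With $u=u(t,x)$ and $v=v(t,y)$ we have
\[
\partial_t(u-v)=(\nabla_x+\nabla_y)\cdot\big(D(u)\nabla u-D(v)\nabla v\big),\qquad(\nabla_x+\nabla_y)\varphi=0.
\]
Therefore
\begin{align*}
\frac d{dt}\iint\eta(u-v)\varphi&=-\iint\eta''(u-v)\,\varphi\,\big(|\Sigma(u)\nabla u-\Sigma(v)\nabla v|^2-\nabla u\cdot M(u,v)\nabla v\big)\\
&\le\sum_{i,l}\iint K_{il}(u,v)\,\partial_{x_i}\partial_{y_l}\varphi,
\end{align*}
where $K(r,s):=\int_0^r\int_0^s\eta''(r'-s')M(r',s')\,ds'\,dr'$. The function $M$ is bounded, continuous in $(0,1)^2$ and zero on the diagonal. Hence $K\to0$ uniformly as $\eps\to0$, and $\iint|u-v|\varphi$ is nonincreasing in time. We conclude by letting $\varphi$ tend to a Dirac mass.
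\end{proof}

\section{The superposition principle}
\begin{theorem}[{\cite[Theorem~7.1]{AT14}}]\label{T:super}
Let $c=(c_k)$ be a Borel vector field on $\R^{\mathbb N}$. Let $(\mu_t)_{t\in[0,T]}$ be a weakly continuous curve of probability measures with $\int_0^T\int|c_k|\,d\mu_t\,dt<\infty$ for all $k$. Assume that
\[
\frac d{dt}\int\Psi\,d\mu_t=\int\sum_kc_k\,\partial_k\Psi\,d\mu_t
\]
in the sense of distributions, for all bounded smooth functions $\Psi$ of finitely many coordinates with bounded derivatives. Then there is a probability measure on $C([0,T];\R^{\mathbb N})$ with time marginals $\mu_t$ that is concentrated on curves $\gamma$ with absolutely continuous coordinates and $\dot\gamma_k=c_k(\gamma)$ a.e.\ for all $k$.
\end{theorem}

\end{document}
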